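\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={blue},citecolor={red}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}

\begin{document}

\title{Angular momentum in the Navier-Stokes equations:\\ a Liouville theorem and local small-swirl regularity}
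\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a stationary Navier-Stokes flow in $\R^3$ with finite Dirichlet integral and zero limit at infinity is trivial if its angular momentum $\Gamma$ about a single axis is $O(|x|^{1/4})$. No symmetry is needed, and nothing further is assumed about the other two velocity components. In particular, Leray's Liouville problem has a positive answer for axially symmetric flows with bounded $\Gamma$. For time-dependent axially symmetric suitable weak solutions, we prove regularity when $\|\Gamma\|_{L^\infty}$ is below a negative power of the logarithm of the local energy. The earlier threshold of Lei and Ren was a negative power of the energy itself. We deduce new one-point regularity criteria and a partial regularity theorem.
\end{abstract}

\section{Introduction}

This paper concerns the three-dimensional incompressible Navier-Stokes equations
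\begin{equation}\tag{NS}\label{NS}
\partial_t v-\Delta v+(v\cdot\nabla)v+\nabla p=0,\qquad \nabla\cdot v=0 .
\end{equation}
In cylindrical coordinates $(\vr,\theta,z)$ we write $v=v^\vr e_\vr+v^\theta e_\theta+v^ze_z$. The angular momentum about the $z$-axis is
$$\Gamma=\vr v^\theta=x_1v_2-x_2v_1 .$$
Its supremum is invariant under the scaling $v\mapsto\lambda v(\lambda x,\lambda^2t)$. The flow is axially symmetric if $v^\vr,v^\theta,v^z,p$ do not depend on $\theta$. In that case
\begin{equation}\label{Gamma}
\partial_t\Gamma+b\cdot\nabla\Gamma-\Delta\Gamma+\frac2\vr\partial_\vr\Gamma=0,\qquad b=v^\vr e_\vr+v^ze_z,
\end{equation}
so the maximum principle bounds $\Gamma$ a priori. We ask how much of the flow such a bound controls.

Axially symmetric flows with $\Gamma=0$ are globally regular \cite{Lady,UY}. With swirl, Type I singularities are excluded \cite{CSTY,KNSS,Seregin20}, and regularity follows from a logarithmic modulus of continuity of $\Gamma$ at the axis; see Lei-Zhang \cite{LZ}, Wei \cite{Wei} and the recent work of Palasek \cite{Palasek}. The blow-up with smooth forcing in \cite{OpenAI,LR2} uses non-symmetric oscillations and leaves the axially symmetric problem open. We need some standard notions to state what is known locally.

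\begin{definition}
Let $Q(r)=B(r)\times(-r^2,0)$ and $Q(r,w)=w+Q(r)$. A \emph{local suitable weak solution} in $Q(1)$ is a distributional solution of \eqref{NS} with $v\in L^\infty_tL^2_x$, $\nabla v\in L^2$ and $p\in L^{3/2}$, for which
$$\partial_t|v|^2-\Delta|v|^2+\nabla\cdot\big((|v|^2+2p)v\big)+2|\nabla v|^2\le0$$
in distributions. A point $w$ is \emph{regular} if $v$ is bounded in some $Q(r,w)$. The other points form the singular set $\cS[v]$. We put
$$\cG=\int_{Q(1)}\big(|v|^3+|p|^{3/2}\big)\,dxdt,\qquad \cH=\int_{Q(1)}|\nabla v|^2\,dxdt .$$
\end{definition}

\begin{theorem}[Lei-Ren \cite{LR}]\label{thm-LR}
There is an absolute constant $c>0$ such that an axially symmetric local suitable weak solution in $Q(1)$ is regular in $\overline{Q(\frac12)}$ whenever
$$\|\Gamma\|_{L^\infty(Q(1))}\le c\,\big[(\min\{\cH,\cG\}+1)\ln(\cG+2)\big]^{-3/2}.$$
\end{theorem}

Lei and Ren also showed that the origin is regular if $r^{-1}\int_{Q(r)}|\nabla v|^2=O((\ln|\ln r|)^\mu)$ for a small $\mu>0$. They asked whether the threshold in Theorem \ref{thm-LR} can be made independent of $v^\vr$ and $v^z$, and whether $(\ln|\ln r|)^\mu$ can be replaced by $|\ln r|$.

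The bound on $\Gamma$ passes to blow-up limits, so the same issue arises for Liouville theorems. There it is already present for stationary flows.

\begin{definition}
A \emph{D-solution} is a smooth time-independent solution of \eqref{NS} in $\R^3$ with $\nabla v\in L^2(\R^3)$ and $v(x)\to0$ as $|x|\to\infty$.
\end{definition}

Leray's Liouville problem asks whether every D-solution is zero; see \cite[Section X.9]{Galdi}. It is open, also under axial symmetry. The answer is positive if $v\in L^{9/2}$ \cite{Galdi}, and under related conditions on the whole velocity or vorticity \cite{ChaeWolf,KTW,Seregin16}. For axially symmetric flows it is positive if $\Gamma=0$ \cite{KNSS,KPR}, or if the whole velocity decays at a rate close to $\vr^{-2/3}$ \cite{Wang,Zhao}; see also \cite{WY}. The conditions on $\Gamma$ alone in \cite{ChaeWeng,LZZ} require $\Gamma$ to decay or to lie in some $L^q$ with $q<\infty$, and \eqref{Gamma} then forces $\Gamma=0$. To our knowledge, the case of merely bounded $\Gamma$ had not been settled.

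\subsection{Main results}

\subsubsection{A Liouville theorem}

Our first result needs no symmetry and allows $\Gamma$ to grow.

\begin{mainthm}[Liouville theorem]\label{thm-A}
Let $v$ be a D-solution. If
\begin{equation}\label{hypA}
\liminf_{R\to\infty}\ R^{1/2}\int_{\R^3}\frac{\Gamma^2}{(R^2+|x|^2)^2}\,dx<\infty,
\end{equation}
then $v\equiv0$. In particular, $v\equiv0$ if $|\Gamma|\le C_*(1+|x|)^{1/4}$ for some $C_*$, or if $v^\theta\in L^{4,\infty}(\R^3)$.
\end{mainthm}

Thus every axially symmetric D-solution with bounded $\Gamma$ vanishes. Consequently, no nontrivial D-solution is a locally uniform limit of rescalings, about points of the axis, of an axially symmetric flow with bounded $\Gamma$.

The theorem rests on a scale-invariant inequality. It shows that $\Gamma$ controls the two other components and the head pressure $\Phi=p+\frac12|v|^2$, where $p$ is normalized to vanish at infinity.

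\begin{proposition}\label{prop-virial}
For every D-solution and every $R>0$,
\begin{equation}\label{virial}
\int_{\R^3}\frac{(\vr v^\vr)^2+(R^2+z^2)\big((v^z)^2+|\Phi|\big)}{(R^2+|x|^2)^2}\,dx\le C\int_{\R^3}\frac{1+\Gamma^2}{(R^2+|x|^2)^2}\,dx,
\end{equation}
with an absolute constant $C$.
\end{proposition}

The sign of $\Phi$ is a classical tool \cite{GW}. Its use in weighted momentum identities goes back to Frehse-R\r{u}\v{z}i\v{c}ka \cite{FR}; see also \cite{SS,CC}, and \cite{JX,KPR,ChaeWeng} for identities in cylindrical coordinates. The new point is the choice of test field. It decays like $|x|^{-1}$, which is just enough for a D-solution, and $\Gamma^2$ is the only quadratic term with an unfavourable sign.

\subsubsection{Regularity in the axially symmetric case}

For time-dependent flows we remove the factor $\min\{\cH,\cG\}$ from Theorem \ref{thm-LR}. For a given small swirl, the admissible energy becomes exponentially larger.

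\begin{mainthm}[local small-swirl regularity]\label{thm-B}
There are absolute constants $c_*,M_*>0$ with the following property. Let $v$ be an axially symmetric local suitable weak solution in $Q(1)$ with
\begin{equation}\label{hypB}
\|\Gamma\|_{L^\infty(Q(1))}\le c_*\,[\ln(\cG+2)]^{-5/4}.
\end{equation}
Then $v$ is regular in $\overline{Q(\frac12)}$, and $|v|\le(\cG+2)^{M_*}$ there.
\end{mainthm}

Like \cite{LR}, we use the vorticity system of Chen-Fang-Zhang \cite{CFZ} and logarithmic Hardy inequalities in the manner of \cite{LZ,Wei}. The difference is the localization in $z$. In \cite{LR} the domain is cut inside intervals of regularity, whose length may be exponentially small in $\cH$. We cut along two planes on which the maximal function of the dissipation is controlled, and we need no pointwise estimate on them. We then run a scale-invariant continuity argument for $|v|$ multiplied by the distance to the planes.

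Theorem \ref{thm-B} involves only one cylinder. It therefore gives criteria in which $\Gamma$ is tested at one point and along one sequence of scales.

\begin{mainthm}[one-point criteria]\label{thm-C}
Let $v$ be an axially symmetric local suitable weak solution in $Q(1)$, and let $\gamma(r)=\|\Gamma\|_{L^\infty(Q(r))}$. The origin is regular in each of the following cases.
\begin{enumerate}
\item[(i)] $\liminf_{r\to0}|\ln r|^{5/4}\gamma(r)=0$.
\item[(ii)] $r^{-1}\int_{Q(r)}|\nabla v|^2=O(|\ln r|^{\alpha})$ for some $\alpha>0$, and $\liminf_{r\to0}(\ln|\ln r|)^{5/4}\gamma(r)=0$.
\end{enumerate}
\end{mainthm}

Let $\cP^f$ be the parabolic Hausdorff measure with gauge $f$. It was proved in \cite{LR} that $\cP^f(\cS[v])=0$ for $f(r)=r|\ln r|$. Any logarithmic modulus for $\Gamma$ improves this beyond all powers of $|\ln r|$.

\begin{mainthm}[partial regularity]\label{thm-D}
Let $v$ be an axially symmetric local suitable weak solution in $Q(1)$. Suppose that $|\Gamma|\le C_*|\ln\vr|^{-k}$ for $\vr<\frac12$, where $0<k<\frac54$. Then there is $a=a(C_*)>0$ such that
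$$\cP^f(\cS[v])=0\quad\text{for}\quad f(r)=r\exp\big(a|\ln r|^{4k/5}\big).$$
\end{mainthm}

\begin{remark}
These results fall short of answering the two questions of Lei and Ren. The threshold \eqref{hypB} still depends on the energy, and Theorem \ref{thm-C}(ii) needs a double-logarithmic condition on $\Gamma$. We do not claim that the exponent $\frac54$ is optimal, nor any improvement on \cite{Palasek} for the Cauchy problem. Leray's problem remains open when \eqref{hypA} fails about every axis.
\end{remark}

\subsection{Organization}

Section \ref{sec-pre} fixes notation and collects the known results that we use. Section \ref{sec-liouville} proves Proposition \ref{prop-virial} and Theorem \ref{thm-A}. Section \ref{sec-axi}, which is independent of Section \ref{sec-liouville}, proves an a priori estimate for bounded solutions and then Theorems \ref{thm-B}, \ref{thm-C} and \ref{thm-D}.

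\section{Preliminaries}\label{sec-pre}

\subsection{Notations}

\begin{itemize}
\item $C$ denotes a positive absolute constant, which may change at each occurrence, also in exponents. $X\lesssim Y$ means $X\le CY$.
\item $\omega=\nabla\times v$, and $\cL=\Delta+\frac2\vr\partial_\vr$.
\item For $w=(x,t)$ we use the scale-invariant quantities
\begin{gather*}
A(r,w)=\operatorname*{ess\,sup}_{t-r^2<s<t}\frac1r\int_{x+B(r)}|v(\cdot,s)|^2,\qquad E(r,w)=\frac1r\int_{Q(r,w)}|\nabla v|^2,\\
F(r,w)=\frac1{r^2}\int_{Q(r,w)}|v|^3,\qquad D(r,w)=\frac1{r^2}\int_{Q(r,w)}|p|^{3/2},
\end{gather*}
and $\cG(r,w)=F(r,w)+D(r,w)$. We omit $w$ when it is fixed.
\end{itemize}

\subsection{Iteration of scale-invariant quantities}

In this subsection $v$ is a local suitable weak solution in $Q(1)$, and all cylinders lie in $Q(1)$. The following inequalities are standard for $0<2r\le R$; see \cite{Lin} and \cite[Section 2]{LR}:
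\begin{gather}
\cG(r)\lesssim\frac rR\,\cG(R)+\Big(\frac Rr\Big)^2A^{1/2}(R)E(R),\label{it1}\\
D(r)\lesssim\frac rR\,D(R)+\Big(\frac Rr\Big)^2F(R),\label{it2}\\
A(\tfrac9{10}R)+E(\tfrac9{10}R)\lesssim1+\cG(R).\label{it3}
\end{gather}

\begin{theorem}[\cite{CKN,Lin}; see also \cite{LR}]\label{thm-CKN}
We have $\cP^f(\cS[v])=0$ for $f(r)=r$. There is an absolute $\e_*>0$ such that, if $\cG(r,w)\le\e_*$, then $v$ is H\"older continuous in $\overline{Q(r/2,w)}$ and $|\nabla^mv|\le C_mr^{-m-1}$ there for all $m\ge0$.
\end{theorem}

The next lemma is the iteration used in \cite[Sections 2 and 4]{LR}.

\begin{lemma}\label{lem-iter}
Let $H\ge1$. If $E(r,w)\le H$ for $r_1\le r\le r_0$, then $\cG(r_1,w)\lesssim\cG(r_0,w)+H^2$.
\end{lemma}

\begin{proof}
Let $r_1\le r\le r_0$. By \eqref{it1} with $R=r/2$, and by \eqref{it3},
$$\cG(\lambda r)\le C\lambda\,\cG(r)+C\lambda^{-2}H(1+\cG(r))^{1/2}\le\tfrac12\cG(r)+CH^2$$
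for a small absolute $\lambda$. Iterate from $r_0$ down to the last radius which is at least $r_1$.
\end{proof}

\begin{lemma}\label{lem-L6}
If $\Lambda\ge1$ and $\cG+\|v\|_{L^6(Q(1))}\le\Lambda$, then $\cG(r)\lesssim\Lambda^3r^{1/2}$ for $0<r\le1$, with centre at the origin.
\end{lemma}

\begin{proof}
H\"older's inequality gives $F(r)\lesssim\Lambda^3r^{1/2}$. By \eqref{it2}, $D(\lambda r)\le\lambda^{3/4}D(r)+C\Lambda^3r^{1/2}$ for a small absolute $\lambda$. Now iterate.
\end{proof}

\begin{remark}\label{rem-open}
If $w=(x,t)$ is regular and $t<0$, then $v$ is continuous in a full neighbourhood of $w$. Indeed, Lemma \ref{lem-L6} gives an $r$ with $\cG(r,w)<\e_*$. This inequality persists when $t$ is increased slightly, and Theorem \ref{thm-CKN} applies.
\end{remark}

We also use two polynomial estimates of Lei and Ren: their quantitative epoch of regularity, and their estimate away from the axis.

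\begin{lemma}[\cite{LR}]\label{lem-LR}
Put $G=\cG+2$.
\begin{enumerate}
\item[(a)] There are $-\frac14\le t_1<t_2\le-\frac18$ with $t_2-t_1\ge G^{-C}$ such that $|v|\le G^C$ on $B(\frac34)\times[t_1,t_2]$.
\item[(b)] If $v$ is axially symmetric, then it is regular off the axis. For each $\delta>0$, $|v|\le C_\delta G^C$ on $Q(\frac34)\cap\{\vr>\delta\}$.
\end{enumerate}
\end{lemma}

\subsection{D-solutions}

\begin{lemma}\label{lem-D}
Let $v$ be a D-solution. After adding a constant to $p$, we have $p\to0$ at infinity and
\begin{equation}\label{Dspaces}
v\in L^6,\qquad p,\Phi\in L^3,\qquad\nabla p,\nabla\Phi\in L^{3/2},\qquad\nabla^2p\in L^1 .
\end{equation}
Moreover,
\begin{equation}\label{head}
\Delta\Phi-v\cdot\nabla\Phi=|\omega|^2,\qquad\Phi\le0 .
\end{equation}
\end{lemma}

\begin{proof}
The pressure has a limit at infinity by \cite[Theorem X.5.1]{Galdi}, and $v\in L^6$ by Sobolev's inequality. Let $R_i$ be the Riesz transforms. The function $p-R_iR_j(v_iv_j)$ is harmonic, and it is the sum of an $L^3$ function and a function tending to zero. Hence it vanishes. Since $\nabla(v\otimes v)\in L^{3/2}$, this gives the first three statements in \eqref{Dspaces}. By \cite{CLMS}, $-\Delta p=\partial_iv_j\partial_jv_i$ lies in the Hardy space, so $\nabla^2p\in L^1$. The equation in \eqref{head} follows directly from \eqref{NS}. The sign follows from the maximum principle, because $\Phi\to0$ at infinity.
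\end{proof}

\section{The Liouville theorem}\label{sec-liouville}

\begin{proof}[Proof of Proposition \ref{prop-virial}]
Define
$$\sigma=R^2+\frac{z^2}4,\qquad q=\sigma+\vr^2,\qquad X=\frac{(x_1,x_2,0)}{q}.$$
The field $X$ is smooth, and $q$ is comparable to $R^2+|x|^2$. We compute
$$\nabla\cdot X=\frac{2\sigma}{q^2},\qquad v\otimes v:\nabla X=\frac{(v^\vr)^2+(v^\theta)^2}{q}-\frac{\vr v^\vr\,(2\vr v^\vr+\frac12zv^z)}{q^2}.$$
Substituting $p=\Phi-\frac12|v|^2$ and using $\Phi\le0$, we obtain
\begin{equation}\label{algebra}
v\otimes v:\nabla X+p\,\nabla\cdot X=\frac{\Gamma^2-Y}{q^2},
\end{equation}
where
$$Y=(\vr v^\vr)^2+\tfrac12\,\vr v^\vr\,zv^z+\sigma(v^z)^2+2\sigma|\Phi| .$$
Since $\frac12|z|\le\sigma^{1/2}$,
\begin{equation}\label{Ylower}
Y\ge\tfrac12(\vr v^\vr)^2+\tfrac12\sigma(v^z)^2+2\sigma|\Phi| .
\end{equation}
For the viscous term, we have $\Delta X=(x_1,x_2,0)\,\cL(q^{-1})$ and
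$$\cL(q^{-1})=-\frac{17}{2q^2}+\frac{8\vr^2+\frac12z^2}{q^3}.$$
Hence $|\cL(q^{-1})|\le9q^{-2}$, and
\begin{equation}\label{visc}
|v\cdot\Delta X|\le\frac{9|\vr v^\vr|}{q^2}\le\frac{\frac12Y+81}{q^2}.
\end{equation}

Let $\chi_L(x)=\chi(x/L)$, where $\chi\in C_c^\infty(B(2))$, $0\le\chi\le1$ and $\chi=1$ on $B(1)$. Testing the momentum equation with $\chi_LX$ gives
$$\int v\otimes v:\nabla(\chi_LX)+p\,\nabla\cdot(\chi_LX)+v\cdot\Delta(\chi_LX)\,dx=0 .$$
On $\Sigma_L=\{L<|x|<2L\}$ we have $|X|\lesssim L^{-1}$ and $|\nabla X|\lesssim L^{-2}$. The terms containing derivatives of $\chi_L$ are therefore bounded by a multiple of
$$\int_{\Sigma_L}\Big(\frac{|v|^2+|p|}{L^2}+\frac{|v|}{L^3}\Big)dx\lesssim\|v\|_{L^6(\Sigma_L)}^2+\|p\|_{L^3(\Sigma_L)}+L^{-1/2}\|v\|_{L^6},$$
which tends to zero as $L\to\infty$. By \eqref{algebra} and \eqref{visc},
$$\frac12\int\chi_L\frac{Y}{q^2}\,dx\le\int\frac{\Gamma^2+81}{q^2}\,dx+o(1).$$
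The integral on the right is finite by Hardy's inequality, since $|\Gamma|\le|x||v|$. Fatou's lemma and \eqref{Ylower} give \eqref{virial}.
\end{proof}

We now estimate the energy flux through well-chosen spheres.

\begin{proof}[Proof of Theorem \ref{thm-A}]
Let $\cM(R)$ be the integral on the right of \eqref{virial}. The constant term contributes $O(R^{-1})$ to it, so \eqref{hypA} gives
\begin{equation}\label{Mliminf}
\liminf_{R\to\infty}R^{1/2}\cM(R)<\infty .
\end{equation}
By Proposition \ref{prop-virial},
\begin{equation}\label{PhiL1}
\int_{\Sigma_R}|\Phi|\,dx\lesssim R^2\cM(R).
\end{equation}
Put
$$\delta(R)=\|\nabla^2p\|_{L^1(\Sigma_R)}+\|\nabla p\|_{L^{3/2}(\Sigma_R)}+\|p\|_{L^3(\Sigma_R)}+\|\nabla\Phi\|_{L^{3/2}(\Sigma_R)} .$$
By \eqref{Dspaces}, $\delta(R)\to0$ as $R\to\infty$.

Write $S_r=\partial B(r)$. The two-dimensional embedding $W^{2,1}(S_1)\subset L^\infty(S_1)$ and scaling give, for $R<r<2R$,
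$$\sup_{S_r}|p|\lesssim\int_{S_r}\big(|\nabla^2p|+R^{-1}|\nabla p|+R^{-2}|p|\big)\,dS .$$
Integrating in $r$ and using H\"older's inequality, we get
$$\int_R^{2R}\sup_{S_r}|p|\,dr\lesssim\delta(R),\qquad\int_R^{2R}\!\!\int_{S_r}|\nabla\Phi|\,dS\,dr\lesssim R\,\delta(R).$$
By these bounds, \eqref{PhiL1} and Chebyshev's inequality, there is one radius $r\in(R,2R)$ for which
$$\sup_{S_r}|p|\lesssim\frac{\delta(R)}R,\qquad\int_{S_r}|\nabla\Phi|\,dS\lesssim\delta(R),\qquad\int_{S_r}|\Phi|\,dS\lesssim R\,\cM(R).$$
The inequality $\Phi\le0$ implies $|v|^2\le2|p|$, so $|v|\lesssim(\delta(R)/R)^{1/2}$ on $S_r$. Integrating \eqref{head} over $B(r)$, we find
$$\int_{B(R)}|\omega|^2dx\le\int_{S_r}\big(|\nabla\Phi|+|\Phi||v|\big)\,dS\lesssim\delta(R)+\delta(R)^{1/2}R^{1/2}\cM(R).$$
By \eqref{Mliminf}, the right side tends to zero along a sequence $R\to\infty$. Hence $\omega=0$. Then $v$ is harmonic and tends to zero at infinity, so $v\equiv0$.

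If $|\Gamma|\le C_*(1+|x|)^{1/4}$, then \eqref{hypA} follows by direct integration. If $v^\theta\in L^{4,\infty}$, then $\int_{B(L)}\Gamma^2\,dx=O(L^{7/2})$, and \eqref{hypA} follows by summing over dyadic $L\ge R$.
\end{proof}

\section{The axially symmetric case}\label{sec-axi}

Throughout this section $v$ is an axially symmetric local suitable weak solution in $Q(1)$, and $G=\cG+2$. As $G\ge2$, absolute constants can be absorbed into powers of $G$. Put
$$U=\frac{v^\vr}\vr,\qquad V=\frac{v^\theta}\vr,\qquad\Omega=\frac{\omega^\theta}\vr,\qquad J=\frac{\omega^\vr}\vr .$$
Where $v$ is regular these functions are smooth in $x$, also across the axis. They satisfy $\cL U=\partial_z\Omega$ and (see \cite{CFZ})
\begin{align}
(\partial_t+b\cdot\nabla-\cL)\,\Omega&=-2\vr^{-2}\Gamma J,\label{eqOm}\\
(\partial_t+b\cdot\nabla-\cL)\,J&=\vr^{-1}\big(\partial_\vr\Gamma\,\partial_zU-\partial_z\Gamma\,\partial_\vr U\big),\label{eqJ}\\
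(\partial_t+b\cdot\nabla-\cL)\,V&=-2UV.\label{eqV}
\end{align}

\subsection{An a priori estimate}

The first inequality below is well known; compare \cite{HLL,Wei}.

\begin{lemma}\label{lem-elliptic}
Let $W\in C_c^\infty(\R^3)$ be axially symmetric. Then
$$\|\Delta W\|_{L^2}^2+4\|\vr^{-1}\partial_\vr W\|_{L^2}^2\le\|\cL W\|_{L^2}^2,\qquad\sup_\vr\int|\partial_zW(\vr,z)|^2dz\lesssim\|\cL W\|_{L^2}^2 .$$
\end{lemma}

\begin{proof}
On expanding $\|\cL W\|_{L^2}^2$, the cross term is a positive multiple of
$$\iint\Delta W\,\partial_\vr W\,d\vr dz=\iint\frac{(\partial_\vr W)^2}\vr\,d\vr dz+\frac12\int(\partial_zW)^2(0,z)\,dz\ge0 .$$
This proves the first inequality. The second follows from it, because
$$\int(\partial_zW)^2(\vr,z)\,dz=2\int_\vr^\infty\!\!\int\partial_z^2W\,\partial_\vr W\,dz\,d\vr'\lesssim\|\Delta W\|_{L^2}\|\vr^{-1}\partial_\vr W\|_{L^2}.\qedhere$$
\end{proof}

The next proposition replaces an assumed bound $K$ by one that depends on $K$ only through $\ln K$.

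\begin{proposition}\label{prop-apriori}
There are absolute constants $c_0,C_0>0$ such that the following holds for every $K\ge3$. If
$$|v|\le K\quad\text{and}\quad|\Gamma|\le c_0(\ln K)^{-5/4}\quad\text{in }Q(1),$$
then $|v|\le(G\ln K)^{C_0}$ in $\overline{Q(\frac14)}$.
\end{proposition}

\begin{proof}
Put $\e=c_0(\ln K)^{-5/4}$ with $c_0<1$, and $N=\ln(K/\e)$. Then $1\le N\le(3+|\ln c_0|)\ln K$, so
\begin{equation}\label{small}
\e^2N^{5/2}\le c_0^2(3+|\ln c_0|)^{5/2}.
\end{equation}
The right side tends to zero with $c_0$, and we assume that it is at most $1$. We have $|\Gamma|\le\beta(\vr):=\min\{\e,K\vr\}$, and
\begin{equation}\label{beta}
\int_0^1\beta^2\,\frac{d\vr}\vr\lesssim\e^2N,\qquad\int_0^1\beta\,\ln\frac1\vr\ \frac{d\vr}\vr\lesssim\e N^2 .
\end{equation}
These are the only places where the size of $K$ enters. By Lemma \ref{lem-L6} and Theorem \ref{thm-CKN}, all spatial derivatives of $v$ are bounded in $Q(\frac9{10})$, which justifies the computations below.

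\textbf{Step 1: localization.} Take a smooth cut-off $\eta=\eta_1(\vr)\eta_2(z,t)$ with $0\le\eta\le1$. Let it equal $1$ for $\vr,|z|\le\frac12$, $t\ge-\frac14$, and be supported in $\vr,|z|\le\frac35$, $t\ge-\frac12$. Note that $\partial_\vr\eta=0$ for $\vr\le\frac12$. Space-time norms are taken over $Q(\frac9{10})$, and $\|\cdot\|$ denotes the norm of $L^2(B(\frac9{10}))$ at a fixed time. Let
$$\|g\|_*^2=\sup_t\|g\|^2+\int\|\nabla g\|^2dt .$$
For $g$ supported in the support of $\eta$, we have $\|g\|_{L^{10/3}}\lesssim\|g\|_*$.

Since $|U|+|V|\lesssim|\nabla v|$ and $|\Omega|+|J|\lesssim|\nabla v|/\vr$, inequality \eqref{it3} and H\"older's inequality give
\begin{equation}\label{low}
\|U\|_{L^2}+\|V\|_{L^2}+\|\Omega\|_{L^{1/2}}+\|J\|_{L^{1/2}}\le G^C .
\end{equation}
Let $g$ be one of $\Omega,J,V$, let $S$ be the right side of its equation, and let $m\ge51$. Then $\eta^{m-1}|g|\le|\eta^mg|^{50/51}|g|^{1/51}$, so H\"older's inequality gives
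\begin{equation}\label{interp}
\|\eta^{m-1}g\|_{L^3}\le\|\eta^mg\|_{L^{10/3}}^{50/51}\|g\|_{L^{1/2}}^{1/51}\le G^C\|\eta^mg\|_*^{50/51}.
\end{equation}
Test the equation with $\eta^{2m}g$. The term $\frac2\vr\partial_\vr$ produces an integral over the axis with a favourable sign. The terms containing derivatives of $\eta$ are bounded by a multiple of
$$\iint(1+|v|)\,\eta^{2m-2}g^2\le\big\|1+|v|\big\|_{L^3}\|\eta^{m-1}g\|_{L^3}^2 .$$
For $m\in\{51,102\}$, \eqref{interp} and Young's inequality now yield
\begin{gather}
\|\eta^mg\|_*^2\lesssim\int\Big|\int S\,\eta^{2m}g\,dx\Big|\,dt+G^C,\label{energy}\\
\|\eta^{m-1}g\|_{L^2}\lesssim\|\eta^mg\|_*+G^C.\label{lower}
\end{gather}
From now on $m=51$, $\phi=\eta^m$ and $W=\phi U$.

\textbf{Step 2: the estimate for $\Omega$.} For an axially symmetric $g$ supported in $\vr<1$, the Cauchy-Schwarz inequality in $\vr$ gives
$$\int g^2(\vr,z)\,dz\lesssim\ln\frac1\vr\ \|\nabla g\|^2 .$$
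Apply this to $\phi J$ and $\phi\Omega$. By \eqref{beta},
$$\int\vr^{-2}|\Gamma|\,|\phi J|\,|\phi\Omega|\,dx\lesssim\e N^2\|\nabla(\phi J)\|\,\|\nabla(\phi\Omega)\| .$$
Thus \eqref{eqOm} and \eqref{energy} give
\begin{equation}\label{estOm}
\|\phi\Omega\|_*\lesssim\e N^2\|\phi J\|_*+G^C .
\end{equation}

\textbf{Step 3: fixed-time estimates for $U$.} Integrating by parts,
$$\|\eta^{m-1}\nabla U\|^2=-\int\eta^{m-2}U\,\phi\Delta U+\frac12\int U^2\Delta\eta^{2m-2}.$$
Insert $\phi\Delta U=\Delta W-2\nabla\phi\cdot\nabla U-U\Delta\phi$ and absorb the gradient term. With Lemma \ref{lem-elliptic}, we get
$$\|\eta^{m-1}\nabla U\|^2\lesssim\|U\|\,\|\cL W\|+\|U\|^2 .$$
On the other hand, $\cL U=\partial_z\Omega$ gives
$$\cL W=\partial_z(\phi\Omega)-\Omega\,\partial_z\phi+2\nabla\phi\cdot\nabla U+U\cL\phi .$$
Combining the two, we obtain
\begin{equation}\label{LW}
\|\cL W\|\lesssim\|\nabla(\phi\Omega)\|+\|\eta^{m-1}\Omega\|+\|U\| .
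\end{equation}
Next, integrate the identity
$$\partial_\vr(\eta^{2m-2}U^2)=2\eta^{m-2}U\,\partial_\vr W-2\eta^{2m-3}\partial_\vr\eta\ U^2$$
in $z$ and over $(\vr,1)$. This gives
$$\sup_\vr\int\eta^{2m-2}U^2\,dz\lesssim\|U\|\,\|\vr^{-1}\partial_\vr W\|+\|U\|^2 .$$
Since $\phi\,\partial_zU=\partial_zW-U\partial_z\phi$, Lemma \ref{lem-elliptic} implies
$$\sup_\vr\int|\phi\,\partial_zU|^2dz\lesssim\|\cL W\|^2+\|U\|^2 .$$
The same lemma gives $\|\vr^{-1}\phi\,\partial_\vr U\|\lesssim\|\cL W\|+\|U\|$. Using \eqref{beta} for the $z$-derivative and $|\Gamma|\le\e$ for the $\vr$-derivative, we conclude that
\begin{equation}\label{GammaU}
\big\|\vr^{-1}\Gamma\,\phi\nabla U\big\|\lesssim\e N^{1/2}\big(\|\cL W\|+\|U\|\big).
\end{equation}

\textbf{Step 4: the estimate for $J$.} Let $S$ be the right side of \eqref{eqJ}. We move the derivatives off $\Gamma$. There is no boundary term, since $\Gamma=0$ on the axis. Hence
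\begin{align*}
\Big|\int S\phi^2J\,dx\Big|&\le\int\frac{|\Gamma|}\vr\,|\nabla U|\,|\nabla(\phi^2J)|\,dx\\
&\lesssim\big\|\vr^{-1}\Gamma\phi\nabla U\big\|\,\big(\|\nabla(\phi J)\|+\|\eta^{m-1}J\|\big).
\end{align*}
Integrate in time, and use \eqref{low}, \eqref{energy}, \eqref{lower}, \eqref{LW} and \eqref{GammaU}. Since $\e N^{1/2}\le1$, we get
\begin{equation}\label{estJ}
\|\phi J\|_*\lesssim\e N^{1/2}\|\phi\Omega\|_*+G^C .
\end{equation}
Insert this into \eqref{estOm}. By \eqref{small}, we may fix $c_0$ so small that the resulting term $C\e^2N^{5/2}\|\phi\Omega\|_*$ is absorbed. With $\Lambda=G\ln K$, it follows that
\begin{equation}\label{closed}
\|\phi\Omega\|_*+\|\phi J\|_*+\|W\|_{L^2_tL^\infty_x}\le\Lambda^C .
\end{equation}
For the last term we used \eqref{LW} and $\|W\|_{L^\infty_x}\lesssim\|\Delta W\|$.

\textbf{Step 5: the pointwise bound.} Apply \eqref{energy} to \eqref{eqV} with the cut-off $\phi^2=\eta^{102}$:
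$$\|\phi^2V\|_*^2\lesssim\|W\|_{L^2_tL^\infty_x}\|V\|_{L^2}\|\phi^2V\|_*+G^C .$$
Hence $\|V\|_{L^{10/3}(Q(1/2))}\le\Lambda^C$. As $|v^\theta|^2=|\Gamma V|\le|V|$, this bounds $v^\theta$ in $L^{20/3}(Q(\frac12))$. Also $\nabla\cdot b=0$ and $\nabla\times b=\vr\Omega e_\theta$. By \eqref{closed}, \eqref{it3} and the interior div-curl estimate, $\|b\|_{L^\infty_tL^6_x(Q(2/5))}\le\Lambda^C$. Altogether,
$$\|v\|_{L^6(Q(2/5))}\le\Lambda^C .$$
For $w\in\overline{Q(\frac14)}$, apply Lemma \ref{lem-L6} after rescaling $Q(\frac1{10},w)$. It gives $\cG(r,w)\le\e_*$ at a radius $r\ge\Lambda^{-C}$. Theorem \ref{thm-CKN} finishes the proof.
\end{proof}

\subsection{Local small-swirl regularity}

\begin{proof}[Proof of Theorem \ref{thm-B}]
It suffices to prove $|v|\le G^C$ in $Q(\frac1{40})$. Indeed, after decreasing $c_*$ we can apply this to the rescaling of $Q(\frac12,w)$ for each point $w\in\overline{Q(\frac12)}$ on the axis. Lemma \ref{lem-LR}(b) covers the remaining points.

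\textbf{Step 1: two planes.} By \eqref{it3}, the function
$$\mu(\zeta)=\int_{Q(9/10)\cap\{x_3=\zeta\}}|\nabla v|^2\,dx_1dx_2dt$$
has integral at most $CG$. Its Hardy-Littlewood maximal function is therefore at most $CG$ outside a set of measure $\frac1{100}$. By Theorem \ref{thm-CKN}, the projection of $\cS[v]$ to the $z$-axis has measure zero. Choose
$$z_1\in(-\tfrac1{10},-\tfrac1{20}),\qquad z_2\in(\tfrac1{20},\tfrac1{10})$$
outside both exceptional sets. Write $w(z,t)=(0,0,z,t)$. For $i=1,2$, $0<r\le\frac12$ and $-\frac14\le t\le0$, we have $E(r,w(z_i,t))\lesssim G$. Lemma \ref{lem-iter} then gives
\begin{equation}\label{planes}
\cG(r,w(z_i,t))\lesssim G^2 .
\end{equation}
Let
$$\cD=\{\vr\le\tfrac1{10},\ z_1\le z\le z_2\},\qquad d(z)=\min\{z-z_1,\,z_2-z\}\le\tfrac1{10}.$$
Take $t_1,t_2$ from Lemma \ref{lem-LR}(a), and put $h=(t_2-t_1)^{1/2}\ge G^{-C}$.

\textbf{Step 2: improvement of a weighted bound.} Let $M\ge2$ and $c_*\le c_0M^{-5/4}$. Suppose that, for some $\tau\in[t_2,0]$,
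\begin{equation}\label{boot}
d\,|v|\le G^M\quad\text{on }\cD\times(t_1,\tau).
\end{equation}
We claim that
\begin{equation}\label{boot2}
d\,|v|\le(MG)^{C_1}\quad\text{on }\cD\times(t_1,\tau),
\end{equation}
where $C_1$ does not depend on $M$.

For $t\le t_2$ this is Lemma \ref{lem-LR}(a). Let $t_2<t<\tau$, and let $x\in\cD$ have coordinates $\vr,z$ with $d=d(z)>0$. Put $\ell=\min\{d/2,h\}$, so that $d/\ell\le G^C$. If $z_i$ is the nearer plane, then $Q(r,w(z,t))\subset Q(r+d,w(z_i,t))$. Hence \eqref{planes} gives
\begin{equation}\label{whitney}
\cG(r,w(z,t))\lesssim(1+d/r)^2G^2\le G^C\quad\text{for }\ell/2\le r\le\tfrac15 .
\end{equation}

If $\vr\ge\ell/4$, apply Lemma \ref{lem-LR}(b) to the rescaling of $Q(2\vr,w(z,t))$. By \eqref{whitney}, it gives $\vr|v(x,t)|\le G^C$. Thus $d\,|v(x,t)|\le G^C$.

If $\vr<\ell/4$, consider $Q(\ell,w(z,t))$. This cylinder lies in $\cD\times(t_1,\tau)$, and its distance to both planes is at least $\ell$. By \eqref{boot}, the rescaled solution is bounded by $K=G^M$. By \eqref{hypB}, its angular momentum is bounded by
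$$c_*(\ln G)^{-5/4}\le c_0(\ln K)^{-5/4}.$$
Proposition \ref{prop-apriori} and \eqref{whitney} give $\ell\,|v(x,t)|\le(G^CM\ln G)^{C_0}$. This proves \eqref{boot2}.

\textbf{Step 3: continuation.} Fix $M$ so large that $(MG)^{C_1}\le\frac12G^M$ for all $G\ge2$, and that \eqref{boot} holds for $\tau=t_2$. Then fix $c_*=c_0M^{-5/4}$. Let $T$ be the supremum of the times $\tau\le0$ for which \eqref{boot} holds. By Step 2,
$$d\,|v|\le\tfrac12G^M\quad\text{on }\cD\times(t_1,T).$$

Suppose that $T<0$. We check that every point of $\cD\times\{T\}$ is regular. Off the axis this is Lemma \ref{lem-LR}(b). At $w(z_1,T)$ and $w(z_2,T)$ it follows from the choice of the planes. At the other points of the axis it follows from the last bound. By Remark \ref{rem-open}, $v$ is continuous near the compact set $\cD\times\{T\}$. So \eqref{boot} holds for some $\tau>T$, a contradiction.

Therefore $T=0$. Since $d\ge\frac1{40}$ for $|z|\le\frac1{40}$, we obtain $|v|\le G^C$ in $Q(\frac1{40})$.
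\end{proof}

\subsection{One-point criteria and partial regularity}

By Theorem \ref{thm-B} and scaling, a singular point $w$ on the axis satisfies
\begin{equation}\label{necessary}
\|\Gamma\|_{L^\infty(Q(r,w))}\,\big[\ln(\cG(r,w)+2)\big]^{5/4}>c_*
\end{equation}
for every $r$ with $Q(r,w)\subset Q(1)$.

\begin{proof}[Proof of Theorem \ref{thm-C}]
We always have $\cG(r)\le r^{-2}\cG$, so $\ln(\cG(r)+2)=O(|\ln r|)$. In case (ii), Lemma \ref{lem-iter} gives $\cG(r)=O(|\ln r|^{2\alpha})$, so $\ln(\cG(r)+2)=O(\ln|\ln r|)$. In either case \eqref{necessary} fails at the origin for some small $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-D}]
Put $a=\frac13(c_*/C_*)^{4/5}$ and $H(r)=\exp(a|\ln r|^{4k/5})$. A singular point $w$ lies on the axis, and \eqref{necessary} gives $\cG(r,w)+2\ge H(r)^3$ for all small $r$. If $E(r,w)\le H(r)$ held for all small $r$, then Lemma \ref{lem-iter} would give $\cG(r,w)=O(H(r)^2)$, which is impossible. Hence there are arbitrarily small $r$ with
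$$\int_{Q(r,w)}|\nabla v|^2\,dxdt>rH(r)=f(r).$$

Given a small $\delta>0$, the parabolic Vitali lemma \cite[Lemma 6.1]{CKN} yields disjoint cylinders $Q(r_i,w_i)$ of this kind, with $r_i<\delta$, such that $\cS[v]$ is covered by cylinders of radii $Cr_i$. Since $H$ is decreasing,
$$\sum_if(Cr_i)\lesssim\sum_if(r_i)\le\int_{Q(1)\cap\{\vr<\delta\}}|\nabla v|^2\,dxdt .$$
The right side tends to zero with $\delta$. Thus $\cP^f(\cS[v])=0$.
\end{proof}

\end{document}
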